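\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Spr}{\mathrm{Spr}}
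\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Jac}{\overline{J}}
\DeclareMathOperator{\df}{def}

\begin{document}

\title[Purity for generic reduced planar curve singularities]{The exact range of purity for Hilbert schemes of generic reduced planar curve singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when the punctual Hilbert schemes of a generic reduced planar curve singularity have pure cohomology. If the weighted initial form of the curve is $\prod_i(y^n-a_ix^m)^{d_i}$, with distinct nonzero $a_i$ and $d_1\geq d_2\geq\cdots$, then the largest gap between degree and weight is exactly $\sum_{i\geq3}\min(d_i-1,i-2)$. So purity, proved by Deng and Su for one branch, holds if and only if at most two of the $d_i$ exceed $1$. The same formula holds for parabolic Hilbert schemes and for the corresponding affine Springer fibers. We also express the mixed Hodge numbers of the compactified Jacobian through Dyck paths and Kostka numbers.
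\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Goresky, Kottwitz and MacPherson \cite{GKM04} conjectured that the affine Springer fibers of Kazhdan and Lusztig \cite{KL88} have pure homology. In \cite{GKM06} they proved this for equivalued elements. They worked there with \emph{generalized affine Springer fibers}, which allow any representation in place of the adjoint one. By Garner--Kivinen \cite{GK23}, the punctual Hilbert schemes $\Hilb^{[\tau]}(C,0)$ of a planar curve singularity are such fibers, for $GL_N$ acting on $\mathfrak{gl}_N\oplus\C^N$, and so are their parabolic variants.

\begin{question}\label{q}
For which reduced planar curve singularities do all the $\Hilb^{[\tau]}(C,0)$ have pure cohomology?
\end{question}

Deng and Su \cite{DS25} proved purity for generic \emph{irreducible} singularities. They constructed an affine paving, starting from the paving of the compactified Jacobian by Gorsky--Mazin--Oblomkov \cite{GMO25}. Among reducible curves, the reduced weighted homogeneous ones $\prod_i(y^n-a_ix^m)=0$ fall under \cite{GKM06}; see also \cite{BHM26}. For an arbitrary branch, Oblomkov \cite{Obl26} has shown that the spaces of lattices have polynomial classes in the Grothendieck ring, which does not decide purity. On the side of knots, Su \cite{Su26} has found a non-generic branch with odd Khovanov--Rozansky homology.

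\subsection*{Main result}

We remove the irreducibility hypothesis of \cite{DS25} and answer Question~\ref{q} for generic curves with any number of branches. Fix coprime integers $n,m\geq1$ and a partition $\bd=(d_1\geq\dots\geq d_c)$ of $d$. Put $N=dn$.

\begin{definition}\label{def:generic}
A reduced planar curve singularity $(C,0)$ over $\C$ is \textbf{generic of type $\bd$} if its branches are
\[
x=t^{d_in},\qquad y=b_it^{d_im}+\lambda_it^{d_im+1}+\cdots\qquad(1\leq i\leq c),
\]
where the $b_i^n$ are nonzero and distinct, and $\lambda_i\neq0$ whenever $d_i>1$.
\end{definition}

Give $x,y$ the weights $n,m$, and write the equation as $f_0+f_1+\cdots$ with $f_j$ of weight $dmn+j$. The definition says that $f_0=\prod_i(y^n-b_i^nx^m)^{d_i}$ and that no repeated factor of $f_0$ divides $f_1$. For $n=m=1$ it covers, after a linear change of coordinates, the general singularity with any given tangent cone.

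For a composition $\ba=(a_1,\dots,a_r)$ of $N$, the parabolic Hilbert scheme $\Hilb^{[\tau]}_\ba(C,0)$ parametrizes chains of ideals $I=I^0\supset\dots\supset I^r=xI$ with $I$ of colength $\tau$ and $\dim I^{i-1}/I^i=a_i$. The case $\ba=(N)$ is $\Hilb^{[\tau]}(C,0)$. Allowing all fractional ideals gives a parahoric affine Springer fiber $X_\ba$ for $GL_N$. The \textbf{defect} of a variety $Y$ is
\[
\df Y=\max\{i-w:\ \Gr^W_wH^i_c(Y,\Q)\neq0\}.
\]
It is zero exactly when $H_c^*(Y)$ is pure. We call $Y$ \textbf{Tate} if only Hodge types $(j,j)$ occur.

\begin{theorem}\label{thm:main}
Let $(C,0)$ be generic of type $\bd$, and put
\[
\beta(\bd)=\sum_{i=3}^{c}\min(d_i-1,\,i-2).
\]
For every $\ba$ and $\tau$, the variety $\Hilb_\ba^{[\tau]}(C,0)$ is Tate and
\[
\df\Hilb_\ba^{[\tau]}(C,0)\leq\df X_\ba=\beta(\bd),
\]
with equality for all large $\tau$. In particular, all the $\Hilb^{[\tau]}(C,0)$ are pure if and only if at most two of the $d_i$ exceed $1$. In that case they have no odd cohomology, and the nested Hilbert schemes $\{I\supset I'\supset(x,y)I\}$ of \cite{ORS18} are also pure and Tate.
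\end{theorem}

The case $c=1$, $\ba=(N)$ is the purity theorem of \cite{DS25}. When $d_3\geq2$, purity fails for the ordinary affine Springer fiber too, and the defect can be arbitrarily large. Our argument is cohomological: we do not construct affine pavings in the new pure cases, and Question~\ref{q} for non-generic curves is not addressed.

Our second result gives the lower bound in Theorem~\ref{thm:main}. Let $\Jac$ be the compactified Jacobian of an integral rational curve whose only singularity is $(C,0)$. Its dimension is $\delta_d=d(dmn-m-n+1)/2$. For a generic branch of type $(j)$, put
\[
h_j=q^{-\delta_j}\sum_i\dim H^{2i}(\Jac)\,q^i.
\]
By \cite{GMO25}, $h_j=\sum_Dq^{-\mathrm{dinv}(D)}$, a sum over $(jn,jm)$-Dyck paths. Set $h_0=1$ and $h_j=0$ for $j<0$. For a partition $\nu$, put
\[
s_\nu=\det(h_{\nu_i-i+j}),\qquad \iota(\nu)=\sum_i\min(\nu_i,i-1).
\]
Thus $\iota(\nu)$ counts the boxes below the diagonal, and $\beta(\bd)=\iota(\bd)-c+1$.

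\begin{theorem}\label{thm:jac}
If $(C,0)$ is generic of type $\bd$, then $\Jac$ is Tate and
\[
\sum_{j,p}\dim\Gr^W_{2j}H^{2j+p}(\Jac)\,q^ju^p=q^{\delta_d}\sum_{\nu\vdash d}K_{\nu\bd}\,(-u)^{\iota(\nu)}s_\nu,
\]
where the $K_{\nu\bd}$ are the Kostka numbers. Moreover, $\df\Jac=\iota(\bd)$.
\end{theorem}

Both theorems rest on a computation of weights for certain open Hessenberg varieties (Theorem~\ref{thm:key}). Carlsson and Mellit \cite[Conj.~A$'$]{CM21} predicted its form, including the statistic $\iota$, in the regular semisimple case. They also related these weights to Tor groups. The reduction to these varieties is the method of \cite{GKM06}. In the form used here it appears in \cite{Obl26}, as does the stratification by Krylov flags. The passage from regular semisimple to regular matrices follows the idea of Brosnan--Chow \cite{BC18}. Section~\ref{sec:AJ} adapts operators of Rennemo \cite{Ren18} and Kivinen \cite{Kiv19}.

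\section{Preliminaries}

\subsection{Weights}

Coefficients are rational and schemes carry their reduced structure. If $Y$ is locally closed in an ind-projective variety, $H_*(Y)$ denotes the colimit of the Borel--Moore homology of $Y\cap Z$ over projective subvarieties $Z$. We put
\[
\df Y=\sup\{i+w:\Gr^W_wH_i(Y)\neq0\}.
\]
For varieties this is the earlier definition. The defect of a complex of mixed Hodge structures is likewise the largest value of degree minus weight in its cohomology.

We use three standard facts. The defect of a finitely stratified space is at most the largest defect of a stratum. For a fibration with constant sheaves $R^j\pi_!\Q$, it is at most the sum of the defects of base and fiber. An iterated affine bundle has the defect of its base. Being Tate passes to the total space in each case.

We use mixed Hodge modules \cite{Sai90}, including equivariant ones \cite{Tub25}.

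\subsection{Planar curve singularities}

Let $R$ be the completed local ring of $(C,0)$, with normalization $\tilde R$ and total ring of fractions $E$. Choose distinct $\zeta_1,\dots,\zeta_c\in\C$ and identify $\tilde R$ with $\prod_i\C[[\zeta-\zeta_i]]$. Put
\[
t_i=\zeta-\zeta_i\in\tilde R,\qquad\varpi=\prod_it_i^{d_i},\qquad V_j=\varpi^j\tilde R/\varpi^{j+1}\tilde R,\qquad V=V_0.
\]
So $t_i$ is a uniformizer on the $i$-th branch and a unit on the others, and $\dim V=d$. Definition~\ref{def:generic} is equivalent to:
\begin{equation}\label{eq:generic}
x\tilde R=\varpi^n\tilde R,\qquad y\tilde R=\varpi^m\tilde R,\qquad \gamma:=y^n/x^m\text{ generates the algebra }V.
\end{equation}
As an endomorphism of $V$, the element $\gamma$ is regular, with eigenvalues of multiplicities $d_1,\dots,d_c$.

Let $\bar x,\bar y$ be the initial forms of $x,y$ in $\bigoplus_jV_j$. Write $j=an+bm$ with $0\leq b<n$, and identify $V$ with $V_j$ through $\bar x^a\bar y^b$. Then $\bar x:V_j\to V_{j+n}$ is the identity, and $\bar y:V_j\to V_{j+m}$ is
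\begin{equation}\label{eq:gammaj}
\gamma_j=\gamma\ \text{ if } n\mid j+m,\qquad \gamma_j=\mathrm{id}\ \text{ otherwise}.
\end{equation}
By \eqref{eq:generic}, the elements $1,\bar y,\dots,\bar y^{N-1}$ are independent over $\C[\bar x]$. They therefore form a basis of $\operatorname{gr}R$, and
\begin{equation}\label{eq:cond}
R\supset\varpi^{Nm}\tilde R,\qquad \dim\tilde R/R=\sum_{j<N}\lfloor jm/n\rfloor=\delta_d.
\end{equation}

\subsection{Affine Springer fibers and compactified Jacobians}

Fix $r$. A \emph{chain} is a sequence $M=M^0\supset\dots\supset M^r=xM$ of $y$-stable $\C[[x]]$-lattices in $E$. Let $X(C)$ be the ind-variety of chains. It is the disjoint union of the $X_\ba$, where $\ba$ has $r$ entries and zeros are allowed. The \emph{index} of $M$ is its relative colength in $R$.

\begin{lemma}[cf.~{\cite[\S5]{KL88}}]\label{lem:KL}
Divide the branches into two curves $C',C''$, so that $E=E'\oplus E''$. Consider the map
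\[
X(C)\to X(C')\times X(C''),\qquad M^\bullet\mapsto(\mathrm{pr}_{E'}M^\bullet,\ M^\bullet\cap E'').
\]
On each locus where the indices of all these lattices are fixed, it is a vector bundle. Its rank is the intersection number $C'\cdot C''$.
\end{lemma}

\begin{proof}
Let $L\subset\Hom_{\C((x))}(E',E'')$ be the lattice of maps sending the first chain into the second. The fiber is $\mathrm{ad}(y)^{-1}L/L$. The determinant of $\mathrm{ad}(y)$ is the resultant of the two equations, which has valuation $C'\cdot C''$.
\end{proof}

Pinch the points $\zeta_i\in\mathbb P^1$ to one point with completed local ring $R$, and let $\Jac=\Jac(C)$ be the compactified Jacobian of the resulting curve. The group $\Lambda\cong\Z^c$ generated by the $t_i$ acts freely on $X_{(N)}$. By Laumon \cite{Lau06}, the natural morphism $X_{(N)}/\Lambda\to\Jac$ is a homeomorphism. Write $[Y]$ for the Hodge--Deligne polynomial, and $q=[\mathbb A^1]$.

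\begin{lemma}\label{lem:jac}
Let $C_1,\dots,C_c$ be the branches. Then
\[
\df\Jac\leq\df X_{(N)}+c-1,\qquad q^{-\delta_d}[\Jac]=\prod_iq^{-\delta_{d_i}}[\Jac(C_i)].
\]
\end{lemma}

\begin{proof}
The index zero part $X^0\subset X_{(N)}$ covers $\Jac$ with group $\Lambda^0\cong\Z^{c-1}$. The spectral sequence
\begin{equation}\label{eq:CL}
H_a(\Lambda^0,H_b(X^0))\Rightarrow H_{a+b}(\Jac)
\end{equation}
is that of the simplicial ind-variety $X^0\times(\Lambda^0)^\bullet$, so it respects mixed Hodge structures \cite{Del74}. It vanishes for $a>c-1$, which gives the inequality.

Iterating Lemma~\ref{lem:KL} attaches to $M$ a fractional ideal on each branch. The locus where all of these have index zero is a fundamental domain for $\Lambda$. It is an iterated affine bundle over $\prod_i\Jac(C_i)$, up to homeomorphism, of rank $\sum_{i<j}C_i\cdot C_j=\delta_d-\sum_i\delta_{d_i}$.
\end{proof}

\subsection{The local Abel--Jacobi map}\label{sec:AJ}

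\begin{proposition}\label{prop:AJ}
The inclusion $\Hilb_\ba^{[\tau]}(C,0)\subset X_\ba$ is injective on homology. If $\df X_\ba$ is finite, it equals $\df\Hilb_\ba^{[\tau]}(C,0)$ for all large $\tau$.
\end{proposition}

\begin{proof}
The index $\tau$ part of $X_\ba$ is the increasing union of the varieties $x^{-k}\Hilb_\ba^{[\tau+kN]}(C,0)$. These parts are isomorphic to one another through $t_1$. So it suffices to show that multiplication by $x$, from $\Hilb_\ba^{[\tau]}(C,0)$ to $\Hilb_\ba^{[\tau+N]}(C,0)$, is injective on homology. Only finitely many colengths are involved, so we may truncate the equation and take $C\subset\mathbb A^2$ algebraic.

Let $\mathsf H^\tau$ be the variety of ideals $I^0\supset\dots\supset I^r\supset xI^0$ in $\C[x,y]$, with steps $\ba$ and with $I^0$ of colength $\tau$. Put $x=u^{r+1}$. Then $\mathsf H^\tau$ is open and closed in the $\mu_{r+1}$-fixed locus of a Hilbert scheme of the $(u,y)$-plane, so it is smooth. Let $\Omega_\epsilon^\tau\subset\mathsf H^\tau$ consist of the chains of subschemes of $C$ supported in the open ball of radius $\epsilon$. The maximal norm of a point of the support is a proper semialgebraic function. Hence $\Hilb_\ba^{[\tau]}(C,0)\subset\Omega_\epsilon^\tau$ is a homotopy equivalence for small $\epsilon$.

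For $a\in C$ with $\epsilon'<|a|<\epsilon$, adding the point $a$ defines $\sigma:\Omega^\tau_{\epsilon'}\to\Omega_\epsilon^{\tau+1}$. Multiplication by $x$ is homotopic to multiplication by $x-s$, which for small $s\neq0$ adds $N$ distinct points. Move these along $C$ to different distances from $0$. Our map becomes a composite of maps $\sigma$, so it remains to show that $\sigma^*$ is surjective.

Let $\Gamma^\tau\subset\mathsf H^\tau\times\mathsf H^{\tau+1}$ be the closure of the set of pairs $(Z,Z\sqcup\{b\})$ with $x(b)\neq0$. The projection $\pi_2$ is proper, and it is generically \'etale on each component. Its target is smooth, so the fundamental class of $\Gamma^\tau$ defines a trace $R\pi_{2*}\Q\to\Q$. Since $\pi_1\pi_2^{-1}(\Omega_\epsilon^{\tau+1})\subset\Omega_\epsilon^\tau$, proper base change gives an operator
\[
T=\pi_{2*}\pi_1^*:H^*(\Omega_\epsilon^\tau)\to H^*(\Omega_\epsilon^{\tau+1}).
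\]
Near the image of $\sigma$, the space $\mathsf H^{\tau+1}$ is the product of an open subset of $\mathsf H^\tau$ with a small ball around $a$. Over this product, $\Gamma^\tau$ has two disjoint parts. One is the section that removes the point near $a$. The other is the product of $\Gamma^{\tau-1}$ with the ball. Therefore
\[
\sigma^*T=1+T\sigma^*,
\]
where the last term is absent for $\tau=0$. The nonzero eigenvalues of $T\sigma^*$ at level $\tau$ are those of $\sigma^*T$ at level $\tau-1$. By induction, all eigenvalues of $\sigma^*T$ are positive integers. So $\sigma^*$ is surjective.
\end{proof}

\section{Stratification and purity}

\subsection{Standard modules and open Hessenberg varieties}

A chain is \textbf{standard} if $\tilde RM=\tilde R$. Then $M$ contains a unit of $\tilde R$, so $M\supset\varpi^{Nm}\tilde R$ by \eqref{eq:cond}. Let $F^i_j\subset V_j=V$ be the image of $M^i\cap\varpi^j\tilde R$. The dimensions $\omega=(\dim F_j^i)$ divide the variety $X^\st$ of standard chains into finitely many strata $X_\omega^\st$.

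Put $G=GL(V)$ and $\fg=\mathrm{End}(V)$. For \emph{any} $\gamma\in\fg$, define $\gamma_j$ by \eqref{eq:gammaj}. Let $U_\omega(\gamma)$ be the variety of families of subspaces $F_j^i\subset V$, of dimensions $\omega$, such that
\begin{equation}\label{eq:U}
F_j^0\supset\dots\supset F_j^r=F_{j-n}^0,\qquad\gamma_jF_j^i\subset F^i_{j+m},\qquad\C[\gamma]F_0^0=V.
\end{equation}
We always assume that $F_j^i=0$ for $j<0$ and $F^i_j=V$ for $j\gg0$. These varieties form a family $\cU_\omega\to\fg$. If $j\geq0$ and $n\mid j+m$, then $F^i_{j+m}\supset F_0^0$. Consequently:
\begin{equation}\label{eq:feedback}
\text{the conditions \eqref{eq:U} are unchanged when an element of $\Hom(V,F_0^0)$ is added to $\gamma$.}
\end{equation}

\begin{proposition}[cf.~\cite{GKM06,Obl26}]\label{prop:bundle}
For $\gamma=y^n/x^m$, the map $X^\st_\omega\to U_\omega(\gamma)$ is an iterated affine bundle whose rank depends only on $\omega$.
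\end{proposition}

\begin{proof}
By Nakayama's lemma and \eqref{eq:generic}, a submodule of $\tilde R$ is standard exactly when $\C[\gamma]F_0^0=V$. Split the $\varpi$-adic filtration of $E$ linearly over $\C((x))$. Let $\fg_\ell$ be the space of $\C((x))$-linear endomorphisms of degree $\ell$. For $F\in U_\omega(\gamma)$, let $\fk_\ell\subset\fg_\ell$ consist of those preserving every $F^i$, and choose a complement $\mathfrak c_\ell$. It is zero for large $\ell$.

Each sequence of $\C[[x]]$-lattices $M^0\supset\dots\supset M^r=xM^0$ with associated graded $F$ has a unique expression $(1+u)F$, with $u=\sum_{\ell\geq1}u_\ell$ and $u_\ell\in\mathfrak c_\ell$. It is $y$-stable if and only if $(1+u)^{-1}y(1+u)$ preserves $F$. In degree $m+\ell$ this condition reads
\[
[\bar y,u_\ell]+(\text{a polynomial in }u_1,\dots,u_{\ell-1})\in\fk_{m+\ell}.
\]

We claim that $[\bar y,\fg_\ell]+\fk_{m+\ell}=\fg_{m+\ell}$. Let $\psi\in\fg_{-m-\ell}$ be orthogonal to the left side for the trace form. Then $\psi$ commutes with $\bar x$ and $\bar y$. Any map $V_{-m-\ell}\to F_0^0$, extended $\bar x$-linearly and by zero on the other degrees modulo $n$, lies in $\fk_{m+\ell}$. So $\psi F_0^0=0$. Since $F_0^0$ generates $\bigoplus_jV_j$ under $\bar x^{\pm1}$ and $\bar y$, we get $\psi=0$.

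The equations can thus be solved for $u_1,u_2,\dots$ in turn, each time with surjective linear part. All choices can be made Zariski locally in $F$. The total rank is $\sum_{\ell=1}^m\dim\mathfrak c_\ell$, which depends only on $\omega$.
\end{proof}

The same proof applies when $y$ depends algebraically on parameters.

Let $\Spr$ be the direct image of $\Q$ under the Grothendieck--Springer map to $\fg$. Write
\[
\Spr=\bigoplus_{\nu\vdash d}\mathsf S^\nu\otimes\cI_\nu,
\]
where the $\mathsf S^\nu$ are the irreducible representations of $\fS_d$, with $\mathsf S^{(d)}$ trivial. Each $\cI_\nu$ is pure of weight $0$, and $\cI_\nu[d^2]$ is a simple perverse sheaf.

\begin{definition}
A complex $\cK$ of mixed Hodge modules on $\fg$ is of \textbf{Springer type} if all its perverse composition factors are among the $\cI_\nu[d^2]$. Its \textbf{multiplicities} are the Hodge structures $m_\nu^{i,w}$ of weight $w$ defined by
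\[
\Gr^W_{w+d^2}\,{}^pH^{i+d^2}(\cK)=\bigoplus_\nu\cI_\nu[d^2]\otimes m_\nu^{i,w}.
\]
If $m_\nu^{i,w}\neq0$, we say that $\nu$ \textbf{occurs with defect} $i-w$.
\end{definition}

Let $\gamma$ be regular with eigenvalue multiplicities $\mu$. The stalk of $\Spr$ at $\gamma$ is $\Q[\fS_d/\fS_\mu]$, in degree $0$ and weight $0$. Taking this stalk is therefore exact on perverse sheaves of Springer type, and
\begin{equation}\label{eq:stalk}
\Gr^W_wH^i(\cK_\gamma)=\bigoplus_\nu(m_\nu^{i,w})^{\oplus K_{\nu\mu}}.
\end{equation}

Let $\cK_\omega$ be the direct image with compact supports of $\Q$ under $\cU_\omega\to\fg$. The following is proved in Section~\ref{sec:key}.

\begin{theorem}\label{thm:key}
The complex $\cK_\omega$ is of Springer type and has Tate multiplicities. Each $\nu$ can occur in it only with defect $\iota(\nu)$.
\end{theorem}

\begin{corollary}\label{cor:st}
The variety $X^\st$ is Tate, and $\df X^\st\leq\iota(\bd)$.
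\end{corollary}

\begin{proof}
We have $\iota(\nu)=\min_k\bigl(\binom k2+\sum_{j>k}\nu_j\bigr)$, and the minimum is attained when $k$ is the length of the diagonal of $\nu$. If $K_{\nu\bd}\neq0$, then $\nu$ dominates $\bd$, so $\iota(\nu)\leq\iota(\bd)$. Now apply Proposition~\ref{prop:bundle} and \eqref{eq:stalk}.
\end{proof}

\subsection{The upper bound for the affine Springer fiber}

\begin{proposition}\label{prop:upper}
The ind-variety $X(C)$ is Tate, and $\df X(C)\leq\beta(\bd)$.
\end{proposition}

\begin{proof}
We use induction on $c$. Let $v_i(M)$ be the least valuation of an element of $M$ on the $i$-th branch. For disjoint $I,L\subset\{1,\dots,c\}$, put
\[
X(I,L)=\{M^\bullet:\ v_i(M)=0\text{ for }i\in I,\quad v_i(M)\geq0\text{ for }i\in L\}.
\]
We show by induction on $|L|$ that, for $I\neq\emptyset$,
\begin{equation}\label{eq:claim}
X(I,L)\text{ is Tate and }\df X(I,L)\leq\beta(\bd)+|I|-1.
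\end{equation}

\smallskip\noindent\textbf{Step 1. The case $L=\emptyset$.}
If $|I|=c$, this is Corollary~\ref{cor:st}. Otherwise, let $C'$ consist of the branches in $I$ and $C''$ of the rest. These curves are generic, say of types $\bd'$ and $\bd''$. By Lemma~\ref{lem:KL}, the part of $X(I,\emptyset)$ of a given index has finitely many strata, each a vector bundle over an open and closed part of $X^\st(C')\times X(C'')$. So $X(I,\emptyset)$ is Tate, of defect at most
\[
\iota(\bd')+\beta(\bd'')=\beta(\bd')+\beta(\bd'')+|I|-1.
\]
The position of a part in $\bd$ is at least its position in $\bd'$ or $\bd''$. Hence $\beta(\bd')+\beta(\bd'')\leq\beta(\bd)$.

\smallskip\noindent\textbf{Step 2. Adding an index $i$ to $L$.}
Put $Y=X(I,L\cup\{i\})$. Then $t_iY$ is closed in $Y$, and
\[
Y\setminus t_iY=X(I\cup\{i\},L),\qquad\bigcup_{k\geq0}t_i^{-k}Y=X(I,L).
\]
So $H_*(X(I,L))$ is the colimit of $H_*(Y)$ along $t_i$, and there is an exact sequence
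\[
H_{j+1}(X(I\cup\{i\},L))\longrightarrow H_j(Y)\xrightarrow{\ t_i\ }H_j(Y).
\]
Both statements remain true for the graded piece of any one Hodge type.

Suppose a nonzero class of some type in $H_j(Y)$ violates \eqref{eq:claim}. It dies in the colimit, by \eqref{eq:claim} for $(I,L)$. So some nonzero class of the same degree and type is killed by $t_i$. That class lifts to $H_{j+1}(X(I\cup\{i\},L))$, with the same type and with defect larger by one. This contradicts \eqref{eq:claim} for $(I\cup\{i\},L)$.

\smallskip\noindent\textbf{Step 3. Conclusion.}
The space $X^+$ of chains with $M\subset\tilde R$ is stratified by the $t_1^kX(\{1\},\{2,\dots,c\})$, $k\geq0$, with finitely many strata in each index. By \eqref{eq:claim} it is Tate, of defect at most $\beta(\bd)$. The same follows for $X(C)=\bigcup_kx^{-k}X^+$.
\end{proof}

\subsection{The compactified Jacobian via Dyck paths}

In this subsection $r=1$, and we write $F_j=F_j^0$.

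\begin{proof}[Proof of Theorem~\ref{thm:jac}]
\textbf{Step 1. A family containing every type.}
Write $x=\varpi^n\xi$ and $y=\varpi^m\eta$. By \eqref{eq:cond}, we may replace $\xi,\eta$ by polynomials in $\zeta$ without changing $R$. Now keep $\xi,\eta$ fixed and let $\varpi$ vary. Let $B\subset\mathbb A^d$ be the open set of monic polynomials $\varpi$ of degree $d$, prime to $\xi\eta$, such that $\eta^n/\xi^m$ generates $\C[\zeta]/\varpi$.

By \eqref{eq:generic}, each $\varpi\in B$ defines a generic singularity, whose type is given by the multiplicities of the roots of $\varpi$. For $d\geq2$ the function $\eta^n/\xi^m$ is not constant, so every partition of $d$ is obtained by choosing general roots. The subalgebras
\[
\C[x,y]+\varpi^{Nm}\C[\zeta]\subset\C[\zeta]
\]
have constant codimension by \eqref{eq:cond}. They define a flat family of integral projective curves. Let $\pi:\mathcal J\to B$ be its relative compactified Jacobian \cite{AK80}.

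\smallskip\noindent\textbf{Step 2. The direct image.}
A torsion-free sheaf of rank one embeds in the direct image of its pullback to $\mathbb P^1$ modulo torsion. This puts the points of $\mathcal J$ in bijection with standard modules.

The modules of colength $k$ in $\tilde R$ that contain $\varpi^{Nm}\tilde R$ form a projective scheme over $B$, which maps to $\mathcal J$. A non-standard one has the same image as a standard module of smaller colength. So the colength defines a closed filtration of $\mathcal J$, and the standard modules of colength $k$ map properly and bijectively onto the $k$-th stratum.

Let $\kappa:B\to\fg$ send $\varpi$ to the matrix of $\eta^n/\xi^m$ on $\C[\zeta]/\varpi$. By Proposition~\ref{prop:bundle}, $R\pi_*\Q$ is an iterated extension of complexes $\kappa^*\cK_\omega[-2e_\omega](-e_\omega)$, where $e_\omega$ is the rank in that proposition.

The sheaf $\kappa^*\Spr$ is the direct image of $\Q$ from the cover of $B$ that orders the roots of $\varpi$. This cover is finite, with smooth irreducible total space and Galois group $\fS_d$. Hence the $\kappa^*\cI_\nu[d]$ are pure, simple and pairwise non-isomorphic. Multiplicities thus make sense on $B$, they are preserved by $\kappa^*$, and \eqref{eq:stalk} holds on $B$. By Theorem~\ref{thm:key}, the multiplicities $m_\nu^{i,w}$ of $R\pi_*\Q$ are Tate and vanish unless $i-w=\iota(\nu)$. Put
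\[
P_\nu=\sum_j\dim m_\nu^{2j+\iota(\nu),2j}\,q^j.
\]
For a fiber of type $\mu$, the left side of the formula in Theorem~\ref{thm:jac} equals
\begin{equation}\label{eq:Pnu}
\sum_\nu K_{\nu\mu}\,u^{\iota(\nu)}P_\nu.
\end{equation}

\smallskip\noindent\textbf{Step 3. One branch.}
For type $(d)$, formula \eqref{eq:stalk} shows that $U_\omega(\gamma)$ has the same Hodge numbers as $U_\omega(e)$, where $e$ is regular nilpotent. By Lemma~\ref{lem:nilp} below, $U_\omega(e)$ is paved by affine cells. These are indexed by the points whose subspaces $F_j$ are spanned by subsets of a Jordan basis $v,ev,\dots,e^{d-1}v$. So $[\Jac]=q^{\delta_d}h_d$, and this is the same for all generic branches of type $(d)$.

For such a point, and for $0\leq i<d$ and $0\leq b<n$, let $\rho_{in+b}$ be the least $j\equiv bm\pmod n$ with $e^iv\in F_j$. The conditions \eqref{eq:U} become
\[
\rho_0=0,\qquad \rho_s\geq0,\qquad\rho_{s+1}\leq\rho_s+m.
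\]
They say that the integers $(sm-\rho_s)/n$ are the column heights of a $(dn,dm)$-Dyck path. Thus $h_d(1)$ is the number of these paths.

\smallskip\noindent\textbf{Step 4. The formula.}
Put $u=-1$ in \eqref{eq:Pnu}. Lemma~\ref{lem:jac} and the Jacobi--Trudi identity give, for every $\mu\vdash d$,
\[
\sum_\nu K_{\nu\mu}(-1)^{\iota(\nu)}P_\nu=q^{\delta_d}\prod_ih_{\mu_i}=q^{\delta_d}\sum_\nu K_{\nu\mu}s_\nu.
\]
The Kostka matrix is invertible, so $P_\nu=(-1)^{\iota(\nu)}q^{\delta_d}s_\nu$. This proves the formula.

\smallskip\noindent\textbf{Step 5. Nonvanishing.}
To get $\df\Jac=\iota(\bd)$, it remains to show that $s_\nu\neq0$ for $\nu=\bd$. We set $q=1$ and count nested paths, in the manner of Loehr--Warrington \cite{LW08}.

Consider lattice paths with east and north steps that stay weakly below the line through the points $O_j=(jn,jm)$, $j\in\Z$. There are $h_j$ paths from $O_0$ to $O_j$. Let $g_j$ count those that meet the line only at their ends. Then $\sum h_jz^j=(1-\sum_{j\geq1}g_jz^j)^{-1}$, so the $j$-th elementary symmetric function specializes to $(-1)^{j-1}g_j$. In Frobenius notation, a hook has the value
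\[
s_{(a|b)}=(-1)^b\sum_{j>b}g_j\,h_{a+b+1-j}.
\]
The sum counts the paths from $O_{-b}$ to $O_{a+1}$ once all steps ending at some $O_j$ with $j\leq0$ are deleted.

Write $\nu=(a_1,\dots,a_k\,|\,b_1,\dots,b_k)$, so that $\sum b_i=\iota(\nu)$. Giambelli's formula is $s_\nu=\det(s_{(a_i|b_j)})$. By planarity, disjoint paths between these endpoints must join $O_{-b_i}$ to $O_{a_i+1}$. The Lindstr\"om--Gessel--Viennot lemma shows that $(-1)^{\iota(\nu)}s_\nu$ is the number of such disjoint systems. There is at least one: let each path take all its east steps first.
\end{proof}

\subsection{The Hilbert schemes of points}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:jac} and Lemma~\ref{lem:jac} give
\[
\df X_{(N)}\geq\iota(\bd)-c+1=\beta(\bd).
\]
Through the action of $y$ on $M/xM$, the map $X_\ba\to X_{(N)}$ is a base change of a partial Grothendieck--Springer map for $\mathfrak{gl}_N$. The direct image of $\Q$ under that map has $\Q$ as a summand. So $H_*(X_\ba)\to H_*(X_{(N)})$ is surjective, and $\df X_\ba\geq\beta(\bd)$. By Proposition~\ref{prop:upper}, equality holds and $X_\ba$ is Tate. Proposition~\ref{prop:AJ} transfers these statements to the Hilbert schemes. A pure Tate variety has no odd cohomology.

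Finally, fix $l=\dim I/I'$. The map from the nested Hilbert scheme to $\Hilb^{[\tau]}(C,0)$ is a base change of
\[
\{(e,W):e\in\mathfrak{gl}_N\text{ nilpotent},\ \operatorname{im}e\subset W,\ \operatorname{codim}W=l\}\longrightarrow\mathfrak{gl}_N.
\]
The direct image of $\Q$ under this map is parabolically induced from the constant sheaves on the nilpotent cone of $\mathfrak{gl}_{N-l}$ and on $0\in\mathfrak{gl}_l$. Up to a shift and twist $[2j](j)$, it is therefore a summand of the Springer sheaf. So the cohomology of the nested Hilbert scheme is, up to $[2j](j)$, a summand of that of $\Hilb^{[\tau]}_{(1^N)}(C,0)$.
\end{proof}

\begin{example}
The curve $(y^c-x^c)^k=x^{ck+1}$ is generic of type $(k,\dots,k)$, with $n=m=1$. Its Hilbert schemes are all pure exactly when $c\leq2$ or $k=1$.

Take $c=3$ and $k=2$, so that $\delta_6=15$. The $h_j$ are the Carlitz $q$-Catalan numbers in $q^{-1}$, and
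\[
s_{(2,2,2)}=-\det(h_{i+j})_{0\leq i,j\leq2}=-q^{-7}.
\]
Hence $\Gr^W_{16}H^{19}(\Jac)$ is one-dimensional. Here $\beta=1$, so in \eqref{eq:CL} this class comes from $H_2(\Lambda^0,H_{17}(X^0))$. Therefore $H^{17}(\Hilb^{[\tau]}(C,0))$ has a class of weight $16$ for all large $\tau$. In particular, these Hilbert schemes have no affine paving.
\end{example}

\section{The weights of the open Hessenberg varieties}\label{sec:key}

We now prove Theorem~\ref{thm:key}. Let $\cN\subset\fg$ be the nilpotent cone. Up to a common shift, the $\cI_\nu|_\cN$ are exactly the simple $G$-equivariant perverse sheaves on $\cN$. So multiplicities are defined for every equivariant complex on $\cN$. A complex of Springer type has the same multiplicities as its restriction to $\cN$. We refer to \cite{Ach21} for the standard facts of Springer theory.

\subsection{Nilpotent fibers}

\begin{lemma}\label{lem:nilp}
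For nilpotent $e$, the variety $U_\omega(e)$ has an affine paving. Its cells are indexed by the points whose subspaces are all spanned by subsets of a fixed Jordan basis.
\end{lemma}

\begin{proof}
For $0\leq b<n$, the $F_j^i$ with $j\equiv bm\pmod n$ form a flag $\Phi_b$. The conditions in \eqref{eq:U} that do not involve $\gamma$ say that $\Phi_0\subset\dots\subset\Phi_{n-1}$ term by term. Choose the flags in this order, each from its largest term down. This shows that they form a tower of Grassmann bundles. The $\gamma$ that carry $\Phi_{n-1}$ into the prescribed terms of $\Phi_0$ form a vector bundle over this tower, and $\cU_\omega$ is open in it. So $\cU_\omega$ is smooth.

At $(\gamma,F)$, the image of the differential of $\cU_\omega\to\fg$ contains $[\fg,\gamma]$. By \eqref{eq:feedback} it also contains $\Hom(V,F_0^0)$. An element orthogonal to both commutes with $\gamma$ and kills $F^0_0$, so it is zero. Hence every $U_\omega(\gamma)$ is smooth.

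Let $\{e^iv_a\}$ be a Jordan basis. Let $\mathbb G_m$ act on $e^iv_a$ with weight $i(d+1)+a$. This action rescales $e$, so it preserves $U_\omega(e)$, and its fixed points are those in the statement. Since $F_0^0$ surjects onto $V/eV$, its limit at $0$ contains every $v_a$. So all limits at $0$ exist in $U_\omega(e)$, and the Bia{\l}ynicki-Birula decomposition is the required paving.
\end{proof}

\subsection{The upper bound}

\begin{lemma}\label{lem:upper}
Let $\cK$ be an equivariant complex on $\cN$, and let $k$ be the length of the diagonal of $\nu$. If $\nu$ occurs in $\cK$ with defect $p$, then for some $e\in\cN$, with $\ell$ Jordan blocks,
\[
p\leq\df\cK_e+\iota(\nu)-\max(\ell-k,0).
\]
If the stalks of $\cK$ are Tate, so are its multiplicities.
\end{lemma}

\begin{proof}
Put $s=\sum_{j>k}\nu_j$ and $\mu=(\nu_1,\dots,\nu_k,1^s)$. Then $K_{\nu\mu}>0$ and $\iota(\nu)=\binom k2+s$. Let $A\subset\cN$ be the affine space of block upper triangular matrices whose diagonal blocks are the nilpotent Jordan blocks of sizes $\mu_j$.

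Parabolic restriction of the Springer sheaf corresponds to restriction from $\fS_d$ to $\fS_\mu$. So for each $\theta\vdash d$,
\[
R\Gamma_c(A,\cI_\theta)=(\mathsf S^\theta)^{\fS_\mu}[-2\dim A](-\dim A).
\]
Hence \eqref{eq:stalk} holds for $R\Gamma_c(A,\cK)$, up to this shift and twist. Centralizers in $G$ are connected, so $\cK$ has constant cohomology sheaves on each orbit. It is thus enough to show that, for an orbit $\mathcal O$ with $\ell$ Jordan blocks,
\begin{equation}\label{eq:pieri}
A\cap\mathcal O\text{ is Tate and }\df(A\cap\mathcal O)\leq\tbinom k2+s-\max(\ell-k,0).
\end{equation}

Build the matrix one diagonal block at a time, and stratify by the Jordan types met along the way. Each step is a base change of a homogeneous fibration over a nilpotent orbit, so its cohomology sheaves are constant. Suppose $(V',e')$ has been built, with $\ell'$ Jordan blocks, and we add a diagonal block of size $h$. The new entries map linearly onto
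\[
\mathrm{Ext}^1_{\C[t]}(\C[t]/t^h,V')=V'/(e')^hV'.
\]
The new Jordan type depends only on the $\mathrm{Aut}(V',e')$-orbit of the extension class, and it has at most $\ell'+1$ blocks.

Multiplying each Jordan block of $V'$ by units divides this space into finitely many orbits $\mathbb G_m^a\times\mathbb A^b$, with $a\leq\ell'$. So the $j$-th step adds at most $j-1$ to the defect. After $k$ steps the defect is at most $\binom k2$, and there are at most $k$ Jordan blocks.

In the remaining $s$ steps, $h=1$. A new column in $\operatorname{im}e'$ creates a Jordan block, and such columns form an affine space. Otherwise the number of blocks is unchanged. The columns giving a fixed type then form a set
\[
(\ker (e')^j+\operatorname{im}e')\setminus(\ker (e')^{j-1}+\operatorname{im}e'),
\]
which is Tate of defect $1$. At least $\ell-k$ of these $s$ steps must create a block. This proves \eqref{eq:pieri}.
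\end{proof}

\subsection{Duality}

On $\cN$, one has
\[
\mathcal A:=\mathrm{Ext}^*_G(\Spr,\Spr)=\Q[z_1,\dots,z_d]\rtimes\fS_d,
\]
where the $z_i$ are the tautological Chern classes \cite{Lus95}. For an equivariant complex $\cK$ on $\cN$, put $\mathbf M(\cK)=\mathrm{Ext}_G^*(\cK,\Spr)$. This is a finitely generated graded $\mathcal A$-module.

\begin{lemma}\label{lem:tor}
Suppose that $\mathbf M(\cK)$ is pure and Tate. Then $\nu$ occurs in $\cK$ with defect $p$ if and only if $\mathsf S^\nu$ occurs in $\Tor_p^{\Q[z]}(\mathbf M(\cK),\Q)$.
\end{lemma}

\begin{proof}
The indecomposable projective modules are the shifts of $\mathbf M(\cI_\nu)=\Q[z]\otimes\mathsf S^\nu$. A projective cover of $\mathbf M(\cK)$ is given by Hodge classes. So it comes from a morphism $\cK\to\cK^0$, where $\cK^0$ is a sum of complexes $\cI_\nu[2j](j)$. The module of the cone is the kernel of the cover, which is again pure and Tate.

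Repeat this with the cone. The algebra $\mathcal A$ has finite global dimension, and $\mathbf M$ vanishes only on the zero complex, so the process stops. We obtain a finite filtration of $\cK$ with pieces $\cK^p[-p]$, such that $\mathbf M(\cK^\bullet)$ is the minimal projective resolution of $\mathbf M(\cK)$.

Consider the spectral sequence of this filtration in perverse cohomology. Its term $E_1^{p,i}$ is the $i$-th perverse cohomology of $\cK^p$, which is pure of weight $i$. By minimality, the maps $\cK^p\to\cK^{p+1}$ have entries in $\mathcal A_{>0}$, so $d_1=0$. The later differentials change the weight, so they vanish too. Thus the occurrences in $\cK$ with defect $p$ are the summands of $\cK^p$.
\end{proof}

Let $V=\bigoplus_{j\geq0}V^j$ be a grading, and let $e\in\cN$ satisfy $eV^j=V^{j+1}$ for all $j$. Let $P$ be the stabilizer of the flag $V^{\leq j}$. Write $\fp$ for its Lie algebra and $\mathfrak u$ for the nilradical of $\fp$. So $\fp$ is the part of $\fg$ of degree $\leq0$. Let $\mathcal L$ be the direct image with compact supports of $\Q$ under the conjugation map $G\times(e+\fp)\to\fg$.

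\begin{lemma}\label{lem:lower}
If $\nu$ occurs in $\mathcal L|_\cN$ with defect $p$, then $p\geq\iota(\nu)$.
\end{lemma}

\begin{proof}
Combining the grading with dilation gives a $\mathbb G_m$-action that contracts $e+\fp$ to $e$. An element of $\mathfrak u$ commuting with $e$ kills $V^0$, so it is zero. Hence $[\fg,e]+\fp=\fg$, and by the contraction the map $G\times(e+\fp)\to\fg$ is smooth. Let $\mathcal B_e$ be the Springer fiber. Adjunction and the contraction give, up to a shift and twist $[2j](j)$,
\[
\mathbf M(\mathcal L|_\cN)=H^*((e+\fp)\cap\cN,\Spr)=H^*(\mathcal B_e).
\]
Let $\mathcal L'$ be the direct image with compact supports of $\Q$ under $G\to\cN$, $g\mapsto geg^{-1}$. Then $\mathbf M(\mathcal L')$ is the costalk of $\Spr$ at $e$. Up to $[2j](j)$, this is the dual module $H_*(\mathcal B_e)$. Both modules are pure and Tate, since $\mathcal B_e$ has an affine paving. The self-duality of the Koszul complex gives
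\[
\Tor_p^{\Q[z]}(H^*(\mathcal B_e),\Q)^*\otimes\mathrm{sgn}\cong\Tor_{d-p}^{\Q[z]}(H_*(\mathcal B_e),\Q).
\]
By Lemma~\ref{lem:tor}, the conjugate partition $\nu'$ occurs in $\mathcal L'$ with defect $d-p$.

The complex $\mathcal L'$ has nonzero stalks only on the orbit of $e$, where the stalk is $R\Gamma_c(Z_G(e),\Q)$. Its defect is the rank of $Z_G(e)$, which is the number $\ell$ of Jordan blocks of $e$. Let $k$ be the length of the diagonal of $\nu$. Lemma~\ref{lem:upper} gives
\[
d-p\leq\ell+\iota(\nu')-\max(\ell-k,0)\leq\iota(\nu')+k=d-\iota(\nu).\qedhere
\]
\end{proof}

\subsection{Krylov flags}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
\textbf{Step 1. Stratification.}
Map $\cU_\omega$ to the variety of pairs $(\gamma,W)$ with $\C[\gamma]W=V$, by taking $W=F_0^0$. Stratify the pairs by the dimensions in the Krylov flag $W+\gamma W+\dots+\gamma^jW$.

Fix a stratum $\Sigma$, and choose $V^\bullet$, $e$ and $P$ as above, with $V^{\leq j}$ of these dimensions. Then $\Sigma=G\times^PH$. Here $H$ is the set of $\gamma$ with $\gamma V^{\leq j}\subset V^{\leq j+1}$ that induce surjections $V^j\to V^{j+1}$. The group $P$ acts transitively on such sequences of surjections. So
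\[
\Sigma=G\times^{P'}(e+\fp),
\]
where $P'\subset P$ is the stabilizer of $e+\fp$. This group is connected, being an extension of the group of graded automorphisms of $(V,e)$ by $\exp\mathfrak u$.

The unipotent group $\exp(\mathfrak u)\ltimes\Hom(V,V^0)$ acts on $e+\fp$ by conjugation and translation. This action is transitive, which is Brunovsk\'y's normal form from control theory. To check it, let $\psi$ be homogeneous of degree $\geq0$ and orthogonal to $[\mathfrak u,e]+\Hom(V,V^0)$. Then $\psi$ commutes with $e$ and kills $V^0$, so $\psi=0$. The orbit of $e$ is therefore open. It is closed because the group is unipotent.

By \eqref{eq:feedback}, this action lifts to the part of $\cU_\omega$ over $(e+\fp)\times\{V^0\}$. So the pullback of $\cU_\omega$ to $G\times(e+\fp)$ is a product with a fixed variety $Y$. As $P'$ is connected, the direct image of $\Q$ from $\cU_\omega$ has constant cohomology sheaves on $\Sigma$. Let $\cK_\Sigma$ be the direct image with compact supports of $\Q$ under $\Sigma\to\fg$. We conclude that $\cK_\omega$ is an iterated extension of the complexes
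\begin{equation}\label{eq:pieces}
\cK_\Sigma\otimes H_c^j(Y)[-j].
\end{equation}

\smallskip\noindent\textbf{Step 2. Springer type and the upper bound.}
The set $H$ is conic and invariant under translation by $\fp$. So the Fourier--Sato transform of $\cK_\Sigma$ is supported on $G\cdot\mathfrak u\subset\cN$. This transform is exact for the perverse $t$-structure, and it takes the simple equivariant perverse sheaves on $\cN$ to the $\cI_\nu[d^2]$. Hence $\cK_\Sigma$ and $\cK_\omega$ are of Springer type.

By Lemma~\ref{lem:nilp}, the stalks of $\cK_\omega$ on $\cN$ are pure and Tate. By Lemma~\ref{lem:upper}, its multiplicities are Tate, and $\nu$ occurs only with defect at most $\iota(\nu)$.

\smallskip\noindent\textbf{Step 3. The lower bound.}
The weights of $H_c^j(Y)$ are at most $j$. By \eqref{eq:pieces}, it remains to show that $\nu$ occurs in $\cK_\Sigma$ only with defect at least $\iota(\nu)$. The $P'$-torsor $G\times(e+\fp)\to\Sigma$ gives a spectral sequence
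\[
{}^pH^i(\cK_\Sigma)\otimes H_c^j(P')\Rightarrow{}^pH^{i+j}(\mathcal L).
\]
The top class of $H_c^*(P')$ has defect $0$. All its other classes have defect at least $1$, since $P'$ is a connected linear group.

Among the occurrences of $\nu$ in $\cK_\Sigma$ with the least defect $p$, take one with $i$ largest, and tensor it with the top class. No differential reaches it, because $j$ is maximal. A nonzero differential from it would give an occurrence of $\nu$ in $\cK_\Sigma$ with defect at most $p$ and larger $i$, which is impossible. So $\nu$ occurs in $\mathcal L$ with defect $p$, and Lemma~\ref{lem:lower} gives $p\geq\iota(\nu)$.
\end{proof}

\end{document}
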